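\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,unicode]{hyperref}

\newtheorem{condition}{Condition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\QQ}{\mathcal{Q}}
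\newcommand{\SSS}{\mathcal{S}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\pa}{\partial}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\im}{\mathrm{i}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Arnold diffusion in the asteroid belt\\ for all small masses of Jupiter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Arnold diffusion along mean motion resonances of the Restricted Planar Elliptic 3 Body Problem in the a priori stable regime: the eccentricity $e_0>0$ of Jupiter is small but fixed, and the mass ratio $\mu$ is any sufficiently small number.

In a compact part of the inner Hill region, all but finitely many resonances carry orbits whose eccentricity sweeps the whole range, in a time $T$ with $\log T\asymp\mu^{-1/2}$. These orbits become dense as $\mu\to0$, and they connect arbitrarily small neighborhoods of any two states with the same semimajor axis. The drift also takes place in the planar planetary 3 Body Problem with a light inner planet. Finally, we obtain drift of order one along every interior resonance of order at least two, which includes the Kirkwood gaps $3:1$, $5:2$ and $7:3$.

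The proofs use no numerical computation and no genericity assumption. The main ingredient is a lower bound for an exponentially small splitting, which we derive from the passage of complex orbits near logarithmic singularities of the averaged potential.
\end{abstract}

\tableofcontents

\section{Introduction}

The Restricted Planar Elliptic 3 Body Problem (RPE3BP) is the basic model for an asteroid which is attracted by the Sun and Jupiter and is too light to act on them. Let the Sun and Jupiter have masses $1-\mu$ and $\mu$, and let $z,z_0\in\CC$ be the positions of the asteroid and of Jupiter relative to the Sun. The point $z_0(t)$ describes a Keplerian ellipse with semimajor axis $1$, period $2\pi$ and eccentricity $e_0$, and $z_0(0)=1-e_0$. The asteroid has the Hamiltonian
\begin{equation}\label{eq:RPE}
H=\frac{|\dot z|^2}{2}-\frac1{|z|}-\mu P,\qquad
P=\frac1{|z-z_0|}-\frac{\Re(z\bar z_0)}{|z_0|^3}-\frac1{|z|}.
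\end{equation}
We consider prograde motions, and we denote by $a$ and $e$ the osculating semimajor axis and eccentricity. For coprime integers $p>q\ge1$, the interior mean motion resonance $p:q$ is located at $a=a_{p:q}=(q/p)^{2/3}$. Its order is $p-q$. The Kirkwood gaps of the asteroid belt lie at resonances of low order.

For $\mu=0$, both $a$ and $e$ are constant. Arnold proved that most planetary motions remain stable for small masses \cite{Arn63}. He conjectured that they coexist with motions along which the actions change by an amount independent of the masses, and that the mechanism of his example \cite{Arn64} produces such motions in the 3 Body Problem.

Along mean motion resonances this has been shown when $\mu\approx10^{-3}$ is fixed and $e_0\to0$, under hypotheses that were checked numerically \cite{FGKR,GKMR1,GKMR2}. In that regime the system is a small perturbation of a chaotic one. Arnold's question concerns the limit in which $e_0$ is fixed and $\mu\to0$, so that the system is a small perturbation of the Kepler problem. This limit is left open in \cite{FGKR}, because the relevant transversality is exponentially small in $\mu$. It is the subject of this paper.

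\subsection{Main results}

\begin{definition}\label{def:unstable}
Fix $e_0$. The resonance $p:q$ is \emph{unstable on $[e_-,e_+]$} if there are $\mu_0,C>0$ with the following property. For every $\mu\in(0,\mu_0)$ there are a collision free solution of \eqref{eq:RPE} and times $0=t_0<t_1<\cdots$ such that
\begin{gather*}
|a(t)-a_{p:q}|\le C\sqrt\mu\quad\text{for all }t\ge0,\qquad e(t_{2j})<e_-,\qquad e(t_{2j+1})>e_+,\\
\exp\big(C^{-1}/\sqrt\mu\big)\le t_{j+1}-t_j\le\exp\big(C/\sqrt\mu\big).
\end{gather*}
\end{definition}

The inner Hill region is
\[
\HH=\Big\{(a,e)\in(0,1)^2:\ \frac1a+2\sqrt{a(1-e^2)}>3\Big\}.
\]
The inequality says that the Tisserand parameter exceeds $3$, which is the usual criterion to separate asteroids from comets. The vertical sections of $\HH$ are intervals which start at $e=0$. For instance, near $a=a_{3:1}$ they contain $0<e\le0.74$. At this distance from the Sun, such orbits range from almost circular ones to orbits that cross those of Mars and the Earth.

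\begin{theorem}\label{thm:main}
Let $\BB=[a_-,a_+]\times[e_-,e_+]\subset\HH$. There exists $e_0^*>0$ such that, for every $e_0\in(0,e_0^*)$, all but finitely many of the resonances with $a_{p:q}\in[a_-,a_+]$ are unstable on $[e_-,e_+]$.
\end{theorem}

Since resonances are dense, the instability is present everywhere in the limit $\mu\to0$. By a state we mean a point $(z,\dot z,t\bmod2\pi)$.

\begin{corollary}\label{cor:dense}
Let $\BB$ be as above, and fix $e_0>0$ small enough. For every $\de>0$ there exists $\mu_0>0$ such that the following holds for all $\mu\in(0,\mu_0)$. Given any two states with $(a,e)\in\BB$ and with the same value of $a$, some orbit goes from the $\de$-neighborhood of the first to the $\de$-neighborhood of the second.
\end{corollary}

The next theorem deals with a prescribed resonance. It applies to $3:1$, $5:2$ and $7:3$.

\begin{theorem}\label{thm:kirkwood}
Let $p-q\ge2$, and let $e_c\in(0,1)$ be the root of $p^2(1-e)=q^2(1+e)^3$. There is a set $\mathcal Z\subset(0,e_c)$, without accumulation points in $[0,e_c)$, with the following property. If $[e_-,e_+]\subset(0,e_c)\setminus\mathcal Z$, then for every sufficiently small $e_0>0$ the resonance $p:q$ is unstable on $[e_-,e_+]$.
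\end{theorem}

In particular, there is $e_+>0$, depending only on the resonance, such that one can take $e_-$ arbitrarily small. For $3:1$ one has $e_c\approx0.57$.

Finally, the asteroid may have positive mass.

\begin{theorem}\label{thm:planetary}
Let $\BB$ and $e_0$ be as in Theorem \ref{thm:main}, and fix a sufficiently small $\mathfrak m>0$. Then the conclusion of Theorem \ref{thm:main} holds for the inner planet of the planar 3 Body Problem with masses $1$, $\mu$ (outer planet) and $\mathfrak m\mu$ (inner planet). Along these orbits the outer planet has semimajor axis $1+\OO(\sqrt\mu)$ and eccentricity $e_0+\OO(\mathfrak m)+\OO(\sqrt\mu)$.
\end{theorem}

\begin{remark}
The thresholds for $e_0$ and $\mu$ are not explicit, so we make no claim for the actual values of Jupiter. The semimajor axis does not drift, and we do not estimate the measure of the drifting orbits. We do not know whether $\mathcal Z$ is empty.
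\end{remark}

\subsection{Literature}

The closest works are \cite{FGKR}, which constructs drifting orbits along the resonances $3:1$ and $1:7$, and the papers \cite{GKMR1,GKMR2} by Guardia, Kaloshin, Mart\'in and Rold\'an. The latter construct a normally hyperbolic lamination at $3:1$ and prove a diffusion limit on it. The present paper grew out of \cite{GKMR1}, and we drift along the same kind of cylinder. Our regime $\sqrt\mu\ll e_0$ is the one in which Wisdom and Neishtadt explained jumps of the eccentricity by adiabatic arguments \cite{Wis,NS}. Those jumps take place within one energy level of the averaged Hamiltonian. The orbits constructed here cross these levels.

Other proofs of Arnold diffusion in the 3 Body Problem concern near collision orbits \cite{Bol}, neighborhoods of a Lagrange point, with computer assistance \cite{CG1,CG2}, or nearly parabolic orbits \cite{DKRS,GPS}. For the latter, all masses and eccentricities are treated in \cite{HW} and in the companion papers announced there. For four bodies, see \cite{CFG}. Diffusion in generic a priori stable systems is the subject of \cite{KZ} in the smooth case and of the preprint \cite{Gul} in the analytic case. Genericity results say nothing about a given Hamiltonian.

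Several ideas that we use are due to others. In systems with three time scales, introduced in \cite{CGa}, the gaps between invariant tori can be much smaller than the splitting. This was shown by Gallavotti, Gentile and Mastropietro \cite{GGM}. The comparison of invariant manifolds near a complex singularity, where their difference is almost periodic, goes back to Lazutkin \cite{Laz,Gel}. For its use in Celestial Mechanics, see \cite{GMS,BGG}. Excluding the coincidence of separatrices by analytic continuation is in the spirit of Ushiki \cite{Ush}. Poincar\'e \cite[Ch.~VI]{Poi} studied the high harmonics of the perturbing function through its complex singularities.

\subsection{Steps of the proof}

Let $\eps\asymp\sqrt\mu$. Near a resonance there are three rates: $1$ for the Keplerian motion, $\eps$ for the resonant pendulum and $\eps^2$ for the precession of the ellipse.
\begin{enumerate}
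\item In Section \ref{sec:framework} we state three conditions which do not involve $\mu$. Theorem \ref{thm:abstract} says that they imply drift.
\item In Section \ref{sec:cylinder} we construct a cylinder foliated by curves which are invariant up to errors $\exp(-c\eps^{-3/2})$, and a homoclinic channel to it.
\item In Section \ref{sec:splitting} we prove that from \emph{every} one of these curves the channel allows a jump of size at least $\ex^{-C/\eps}$. The pendulum separatrix has two singularities at the same height, whose first harmonics may cancel. Therefore we do not look for an asymptotic formula. We show that a complex orbit changes its energy at the first singularity, and that this changes the phase with which it reaches the second one. This rules out a complete cancellation.
\item In Section \ref{sec:shadowing} we concatenate the jumps.
\item In Appendices \ref{app:high} and \ref{app:low} we prove that the three conditions hold in the cases stated above.
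\end{enumerate}

\section{The a priori stable framework}\label{sec:framework}

\subsection{Resonant coordinates and a new time}

Let $g$ be the longitude of the aphelion. We measure the eccentric and mean anomalies $u,\ell$ from the aphelion, so that
\begin{equation}\label{eq:kepler}
z=a\ex^{\im g}\big(\cos u+e+\im\sqrt{1-e^2}\sin u\big),\qquad r=|z|=a(1+e\cos u),\qquad \ell=u+e\sin u.
\end{equation}
With $L=\sqrt a$, $G=L\sqrt{1-e^2}$ and $I=-H$, the Poincar\'e--Cartan form is $L\,d\ell+G\,dg+I\,dt$. Choose integers with $pq'-qp'=1$ and put
\[
\sigma=p(t-g)-q\ell,\quad 2\pi\chi=q'\ell-p'(t-g),\quad L=-qy_1+q'y_2,\quad I=py_1-p'y_2.
\]
The form becomes $y_1d\sigma+2\pi y_2d\chi+(G+I)dg$. Near the resonant value $y_1=y_*$, the equation $H+I=0$ gives
\[
y_2=\text{const}+q\Big(\frac{3q^2}{2a_{p:q}^2}(y_1-y_*)^2+\mu P\Big)+\cdots.
\]
Let $m_0=6\pi q^3/a_{p:q}^2$, and define $y=-m_0(y_1-y_*)$, $\Gamma=-m_0(G+I)$ and $\eps^2=2\pi qm_0\mu$. Thus $\Gamma$ is a multiple of the Jacobi constant, and for $y=0$ it determines $e$. With $\chi$ as time, the pairs $(\sigma,y)$ and $(g,\Gamma)$ follow the analytic Hamiltonian
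\begin{equation}\label{eq:reduced}
\KK=\KK_0(y)+\eps^2P_1+\eps^4P_2,\qquad \KK_0=\tfrac12y^2+\OO(y^3).
\end{equation}
Here $P_1$ is $P$ times a function $1+\OO(y)$ of $y$, and $P_2$ is a bounded remainder. The Hamiltonian is $2\pi$-periodic in $\sigma,g$, $1$-periodic in $\chi$, and even in $(\sigma,g,\chi)$. Its Poincar\'e map $F$ on $\{\chi=0\}$ is exact symplectic, and it is reversed by $\iota(\sigma,y,g,\Gamma)=(-\sigma,y,-g,\Gamma)$.

Let $R(\sigma,g,\Gamma)$ be the mean of $P$ with respect to $\chi$ at $y=0$, and put $y=\eps Y$. For bounded $Y$,
\begin{equation}\label{eq:F}
F:\quad (\sigma,Y)\mapsto(\sigma+\eps Y,\ Y-\eps R_\sigma)+\OO(\eps^2),\qquad
(g,\Gamma)\mapsto(g+\eps^2R_\Gamma,\ \Gamma-\eps^2R_g)+\OO(\eps^3).
\end{equation}
Neishtadt's theorem \cite{Nei} says that, in an analytic system with one fast phase, the phase can be removed up to an exponentially small remainder, by a change of variables which is canonical if the system is Hamiltonian. Hence, on compact real sets, there is a function $\II$, analytic and bounded on a fixed complex neighborhood, such that
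\begin{equation}\label{eq:integral}
\II=\tfrac12Y^2+R+\OO(\eps),\qquad \II\circ F-\II=\OO(\ex^{-c/\eps}).
\end{equation}
In Sections \ref{sec:framework}--\ref{sec:shadowing} the resonance and $e_0$ are fixed. The positive constants $c,C$ may depend on them, but not on $\eps$.

\subsection{Three conditions on the averaged system}

\begin{condition}\label{cond:1}
For $(g,\Gamma)$ in an annulus, $R(\cdot,g,\Gamma)$ has a unique maximum $\sigma_0(g,\Gamma)$, which is nondegenerate. The maximal value $\ol R$ satisfies $\ol R_\Gamma\ne0$, and for $E$ in a compact interval $\EE$ the level sets $\ol R=E$ are closed graphs $\Gamma=\Gamma_E(g)$. The frequency $\Omega(E)\ne0$ of the Hamiltonian flow of $\ol R$ on these graphs is not constant.
\end{condition}

For $E\in\EE$ let $U(\sigma,g)=E-R(\sigma,g,\Gamma_E(g))$. The \emph{frozen system} has the canonical pairs $(\sigma,Y)$, $(g,J)$ and the Hamiltonian
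\[
K=\tfrac12Y^2-U(\sigma,g).
\]
It is a pendulum which depends on the constant $g$. The area under its upper separatrix is $A(g)=\int_0^{2\pi}\sqrt{2U}\,d\sigma$, an even function of $g$.

To pass to complex values, let $z^*,z_0^*,r_0$ be the analytic continuations of $\bar z,\bar z_0,|z_0|$, and put $Z=z/z_0$, $Z^*=z^*/z_0^*$. Then
\begin{equation}\label{eq:factor}
|z-z_0|^{-1}=r_0^{-1}(1-Z)^{-1/2}(1-Z^*)^{-1/2}.
\end{equation}
We use $u$ as a coordinate, and keep $t$ in the strip where $z_0$ is holomorphic. Then $P$ is holomorphic in
\[
\UU=\{r\ne0,\ Z\notin[1,\infty),\ Z^*\notin[1,\infty)\}.
\]
Fix $y=g=0$, $\Gamma=\Gamma_E(0)$ and a complex $\sigma$. A \emph{loop} is a closed path in the complex phase space along which these variables are constant and $\chi$ increases by $1$. Integrating $P$ along loops in $\UU$ continues $R$ and $U$ analytically.

\begin{condition}\label{cond:2}
For each $E\in\EE$, the maximum at $g=0$ is $\sigma_0=0$. There are $\sigma_1\in\im\RR_+$ and a closed quadrilateral $\SSS$, bounded by $[0,\pi]$, $[0,\sigma_1]$, a vertical segment over $\pi$ and an upper arc, with the following properties. Let $\SSS'$ be the mirror image of $\SSS$ in the line $\Re\sigma=\pi$.
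\begin{itemize}
\item[(a)] There is a continuous family of loops for $\sigma\in\SSS\cup\SSS'$. They are real for real $\sigma$, and lie in $\UU$ for $\sigma\ne\sigma_1,\sigma_1+2\pi$.
\item[(b)] The loop of $\sigma_1$ leaves $\UU$ at one point only, and only because $Z=1$ there. Near this point $\log Z=-B(\sigma)-v^2$, where $v$ is a holomorphic coordinate replacing $\chi$. The function $B$ has a simple zero at $\sigma_1$ and is positive just below it. The loops of nearby $\sigma$ follow the real $v$-axis. The same holds at $\sigma_1+2\pi$.
\item[(c)] $U(\cdot,0)$ does not vanish in $\SSS\setminus\{0,\sigma_1\}$, and the upper arc is the trajectory of $\dot\sigma=\sqrt{2U}$ which issues from $\sigma_1$.
\end{itemize}
\end{condition}

We also denote by $F$ the map obtained by integrating \eqref{eq:reduced} along a complex loop. The next lemma describes it near the singularity. We write $\xi=(\sigma,y,g,\Gamma)$, we let $F_0$ be the time one map of $\KK_0$, and we denote Hamiltonian vector fields by $X$.

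\begin{lemma}\label{lem:singular}
Assume (b). The point $\sigma_1$ extends to a holomorphic function $\sigma_1(y,g,\Gamma)$ with the following property. Put $x=-\im(\sigma-\sigma_1(y,g,\Gamma))$. In a fixed neighborhood of the singular point, for $-5\pi/4<\arg x<\pi/4$ and $|x|\ge C\eps$, the map $F$ is holomorphic and
\begin{equation}\label{eq:singular}
F(\xi)=F_0\big(\xi+\eps^2X_{\wt R}(\xi)\big)+\OO(\eps^4|x|^{-3}),\qquad \wt R=-\cc(\xi)\log(-x)+\mathsf d(\xi).
\end{equation}
Here $\cc,\mathsf d$ are holomorphic at the singular point, $\cc\ne0$, and $\wt R=R$ for $y=0$.
\end{lemma}

\begin{proof}
Remove the flow of $\KK_0$ by variation of constants. The leading term of the new Hamiltonian is $\eps^2P_1(\sigma+\KK_0'(y)(\chi-\chi_0),y,g,\Gamma,\chi)$, where $\chi_0$ is the base point of the loop. Let $\eps^2\wt R$ be its integral along the loop. By the Morse lemma with parameters, we still have $\log Z=-B(\xi)-v^2$. Define $\sigma_1(y,g,\Gamma)$ by $B=0$. Then $B=-x$ times a factor close to a positive constant.

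Near $v=0$, rotate the contour onto $\ex^{\im\pi/4}\RR$. This is an allowed deformation when $\Im B>0$. On the new contour $|B+v^2|\ge c(|x|+|v|^2)$ in the whole sector, and this persists if $\xi$ moves by less than $c'|x|$. Up to a holomorphic term, $P_1$ is $(B+v^2)^{-1/2}$ times a nonvanishing holomorphic function. Expanding this function in powers of $v$ and integrating gives the form of $\wt R$. The coefficient $\cc$ at the singular point is the value of that function times $d\chi/dv$.

The vector field and its derivative are $\OO(\eps^2|B+v^2|^{-3/2})$ and $\OO(\eps^2|B+v^2|^{-5/2})$. Their integrals along the contour are $\OO(\eps^2/|x|)$ and $\OO(\eps^2/|x|^2)$. For $|x|\ge C\eps$ the solution therefore moves by less than $c'|x|$, and it differs from the first Picard iterate by $\OO(\eps^4|x|^{-3})$. The implicit function theorem gives $P_2=\OO(|B+v^2|^{-2})$, which contributes only $\OO(\eps^4|x|^{-5/2})$.
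\end{proof}

By symmetry, $U(\cdot,0)$ is real on the vertical sides of $\SSS$. By (c), it is negative on the left side and positive on the right side. In particular $\cc>0$ at the singular point. The frozen time, measured from the singularity, is
\begin{equation}\label{eq:time}
\mathsf t(x)=\int_0^x(-2U)^{-1/2}dx=x\,\big(2\cc\log(1/|x|)\big)^{-1/2}(1+o(1)).
\end{equation}
The upper arc in (c) is the curve $\mathsf t>0$. Let $T_1$ be the time it takes to reach $\Re\sigma=\pi$. By the correspondence of boundaries, $\int d\sigma/\sqrt{2U}$, normalized to vanish at the upper right corner, maps $\SSS\setminus\{0\}$ onto a half-strip
\begin{equation}\label{eq:strip}
\{\Re s\le0,\ -\rho\le\Im s\le0\},\qquad \rho>0,
\end{equation}
conformally in the interior. The singularity is at $s=-T_1$, and the real separatrix is $\Im s=-\rho$.

For small $K,g$, consider the following solutions of the Hamilton--Jacobi equation, where $\sigma_0,\sigma_1$ are evaluated at $y=0$, $\Gamma=\Gamma_E(g)$:
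\begin{align*}
S^u(\sigma,g,K)&=\int_{\sigma_0}^{\sigma_1}\sqrt{2U}\,d\sigma+\int_{\sigma_1}^{\sigma}\sqrt{2(K+U)}\,d\sigma-T_1K,\\
S^s(\sigma,g,K)&=\int_{\sigma_0+2\pi}^{\sigma_1+2\pi}\sqrt{2U}\,d\sigma+\int_{\sigma_1+2\pi}^{\sigma}\sqrt{2(K+U)}\,d\sigma+T_1K.
\end{align*}
They define two systems of flow box coordinates $(T^*,K,g,\JJ^*)$, $*=u,s$, by $T^*=S^*_K$ and $\JJ^*=J-S^*_g$. The frozen unstable and stable manifolds of the curve $\{\sigma=\sigma_0,\,Y=J=0\}$ are $\{K=\JJ^u=0\}$ and $\{K=\JJ^s=0\}$. The holomorphic function $\AAA(K,g)=S^u-S^s$ satisfies $\AAA(0,g)=A(g)$ and $\nabla\AAA(0,0)=0$. The two systems are related by
\begin{equation}\label{eq:gluing}
T^s=T^u-\AAA_K,\qquad \JJ^s=\JJ^u+\AAA_g.
\end{equation}
Up to a constant, $\AAA_K$ is the time of flight between the two singularities.

\begin{condition}\label{cond:3}
For each $E\in\EE$ we have $A''(0)\ne0$, and $\AAA_K$ is not constant on the germ of the curve $\{\AAA_g=0\}$ at $(0,0)$.
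\end{condition}

\begin{theorem}\label{thm:abstract}
Assume Conditions \ref{cond:1}--\ref{cond:3}. For every small $\eps>0$, the map $F$ has a forward orbit with $|Y|\le C$ along which $\ol R$ stays $C\eps$-close to $\EE$ and comes $C\eps$-close to the two ends of $\EE$ alternately. Each crossing takes between $\ex^{c/\eps}$ and $\ex^{C/\eps}$ iterates.
\end{theorem}

This theorem is proven in Section \ref{sec:shadowing}, with the results of Sections \ref{sec:cylinder} and \ref{sec:splitting}. If the graphs $\Gamma_E$ sweep an annulus containing $\{e_-\le e\le e_+\}$ in its interior, it shows that the resonance is unstable on $[e_-,e_+]$.

\section{The cylinder and its homoclinic channel}\label{sec:cylinder}

We call a quantity \emph{negligible} if it is $\OO(\exp(-c\eps^{-3/2}))$. All real functions below have derivatives of every order bounded uniformly in $\eps$. We often use the interpolation inequality
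\begin{equation}\label{eq:interp}
\|f\|_{C^k}\le C\|f\|_{C^0}^{1-k/N}\|f\|_{C^N}^{k/N}.
\end{equation}
It shows, for instance, that the derivatives of a negligible function are negligible.

\subsection{Approximately invariant curves and their whiskers}

Near the saddles use the coordinates $(E,\theta,v^s,v^u)$. Here $E=\ol R$, $\theta$ is the angle variable of $\ol R$ which vanishes at $g=0$, and
\[
v^u=Y+\la(\sigma-\sigma_0),\qquad v^s=Y-\la(\sigma-\sigma_0),\qquad \la=\sqrt{-R_{\sigma\sigma}(\sigma_0,g,\Gamma)}.
\]
By \eqref{eq:F}, with holomorphic remainders and $v=(v^s,v^u)$, the map $F$ is
\begin{equation}\label{eq:local}
\begin{aligned}
E&\mapsto E+\eps^2\OO(|v|+\eps),& v^s&\mapsto(1-\eps\la)v^s+\eps\OO(|v|^2+\eps),\\
\theta&\mapsto\theta+\eps^2\Omega(E)+\eps^2\OO(|v|+\eps),\qquad& v^u&\mapsto(1+\eps\la)v^u+\eps\OO(|v|^2+\eps).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:tori}
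For $E\in\EE$ there are a number $\omega(E)=\eps^2(\Omega(E)+\OO(\eps))$ and a real closed curve $\TTT_E(\theta)=(E,\theta,0,0)+\OO(\eps)$, holomorphic in a fixed strip, such that
\[
F(\TTT_E(\theta))-\TTT_E(\theta+\omega)\qquad\text{and}\qquad\iota\TTT_E(-\theta)-\TTT_E(\theta)
\]
are negligible. The $\OO(\eps)$ bounds also hold for all derivatives with respect to $E$.
\end{lemma}

\begin{proof}
First regard $\omega=\eps^2\wt\Omega$ as a real parameter, with $\wt\Omega$ near $\Omega(E)$. Write $\TTT=(E+b_1,\theta+b_2,b^s,b^u)$. Let $\Pi$ be the projection on the harmonics $0<|k|\le\eps^{-3/2}$. We solve the invariance equation with its first two components projected:
\begin{gather*}
b_i(\theta+\omega)-b_i(\theta)=\eps^2\Pi f_i,\qquad b_i=\Pi b_i,\qquad i=1,2,\\
b^s(\theta+\omega)-(1-\eps\la)b^s(\theta)=\eps f^s,\qquad b^u(\theta+\omega)-(1+\eps\la)b^u(\theta)=\eps f^u.
\end{gather*}
Here $\la=\la(E,\theta)$, and the functions $f$ collect the other terms of \eqref{eq:local}.

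Use the supremum norm on a strip in which $\Re\la\ge c$. The solution operators $f\mapsto b$ are bounded uniformly in $\eps$. For $b^s,b^u$ they are geometric series. For $b_1,b_2$ they are convolutions with Fourier coefficients $\eps^2/(\ex^{\im k\omega}-1)=\OO(1/|k|)$, hence with kernels bounded in $L^2$.

On a ball of radius $\OO(\eps)$, the functions $f^s,f^u$ have size and Lipschitz constant $\OO(\eps)$. The function $f_1$ has Lipschitz constant $\OO(1)$ in $(b^s,b^u)$ and $\OO(\eps)$ in $(b_1,b_2)$. The function $f_2$ has Lipschitz constant $\OO(1)$ in $(b^s,b^u,b_1)$ and $\OO(\eps)$ in $b_2$. Moreover $\Pi f_i=\OO(\eps)$ at $b=0$. By this triangular structure we get a contraction in a weighted norm, and a solution of size $\OO(\eps)$. The derivatives of the solution operators with respect to $(E,\wt\Omega)$ are uniformly bounded from a strip to any thinner strip. Differentiating the fixed point equation then bounds all derivatives of $b$ by $\OO(\eps)$.

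The discarded high harmonics are negligible on a thinner strip. The mean of the $\theta$-equation reads $\wt\Omega=\Omega(E)+\OO(\eps)$, and we solve it for $\wt\Omega$. Now $F(\TTT)$ is, up to a negligible error, the translate of $\TTT$ by a constant in the coordinate $E$. Such a translation changes $\oint(y\,d\sigma+\Gamma\,dg)$ at the nonzero rate $\oint\pa_E\Gamma_E\,dg+\OO(\eps)$. Since $F$ is exact, the constant is negligible. Finally, by reversibility $\iota\TTT(-\theta)$ solves the same fixed point problem up to a negligible error, so it is negligibly close to $\TTT$.
\end{proof}

Let $\Gamma=\Gamma_{E,\eps}(g)=\Gamma_E(g)+\OO(\eps)$ be the projection of $\TTT_E$, and define $J$ by $\Gamma=\Gamma_{E,\eps}(g)+\eps J$. In the variables $(\sigma,Y,g,J)$, formula \eqref{eq:F} becomes
\begin{equation}\label{eq:euler}
F=\mathrm{Id}+\eps X_K+\OO(\eps^2).
\end{equation}

\begin{lemma}\label{lem:fibers}
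There are $v_0>0$ and real maps $X^u(E,\theta,v)$, holomorphic for $\theta$ in a strip and $|v|<3v_0$, such that $X^u(E,\theta,0)=\TTT_E(\theta)$ and, up to a negligible error,
\[
F(X^u(E,\theta,v))=X^u\big(E,\ \theta+\omega,\ v(1+\eps\la+\eps\OO(|v|+\eps))\big).
\]
The map $X^u$ is $\OO(\eps)$-close, with all derivatives, to the unstable separatrix of the frozen pendulum at $(E,\theta)$, parameterized by $v^u=v$. In the variables $(\sigma,Y,g,J)$, its image for fixed $E$ is $\OO(\eps)$-close to the frozen unstable manifold.
\end{lemma}

\begin{proof}
Put $\TTT_j=\TTT_E(\theta+j\omega)$ and consider $w_{j+1}=F(\TTT_j+w_j)-F(\TTT_j)$. This is the linear system with diagonal $(1,1,1-\eps\la_j,1+\eps\la_j)$, plus a term which vanishes at $w=0$ and has Lipschitz constant $\eps\OO(|w|+\eps)$. We apply Perron's method in the norm $\sup_{j\le0}(1+c\eps)^{-j}|w_j|$: sum the unstable component back from $w_0^u=v$, and the other components forward from $-\infty$. The sums have norm $\OO(1/\eps)$, so we get a contraction. Let $X^u=\TTT_0+w_0$.

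Uniqueness, applied to the shifted sequence, gives the invariance. Smoothness in $E$ follows as in Lemma \ref{lem:tori}, with a smaller weight. The frozen solution, sampled at the times $j\eps$, solves the fixed point equation up to $\OO(\eps)$, which gives the first approximation. For $J$, add the increments given by \eqref{eq:euler} along $\eps^{-2}$ backward iterates, and use that $J=0$ on $\TTT_E$.
\end{proof}

Define $X^s(E,\theta,v)=\iota X^u(E,-\theta,v)$. From now on, $(E,\theta,v^s,v^u)$ denote the coordinates of the point
\[
X^s(E,\theta,v^s)+X^u(E,\theta,v^u)-\TTT_E(\theta),\qquad |v^s|,|v^u|\le2v_0.
\]
We know $F$ on $\{v^s=0\}$ and on $\{v^u=0\}$, and $F-\mathrm{Id}=\OO(\eps)$. By Hadamard's lemma, up to negligible errors $F$ is
\begin{equation}\label{eq:normal}
\begin{gathered}
(E,\theta)\mapsto(E,\theta+\omega(E))+\eps v^sv^u\OO(1),\\
v^s\mapsto v^s(1-\eps\la+\eps\OO(|v|+\eps)),\qquad v^u\mapsto v^u(1+\eps\la+\eps\OO(|v|+\eps)),
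\end{gathered}
\end{equation}
with smooth coefficients. By \eqref{eq:integral}, the nonzero harmonics of $\II\circ\TTT_E$ add up to $\OO(\ex^{-c/\eps})$. Iterating $\eps^{-2}$ times, we see that $\II$ is constant to the same accuracy on both whiskers. Hence
\begin{equation}\label{eq:Ilocal}
\II=\II_0(E)+v^sv^u\big(\tfrac12+\OO(|v|+\eps)\big)+\OO(\ex^{-c/\eps}),\qquad \II_0'=1+\OO(\eps).
\end{equation}

\subsection{The jump along the channel}

Fix a large $T_0$ and a small $\tau_0$, and let $n_0=\lceil T_0/\eps\rceil$. For $|\tau|\le\tau_0$, let $v(E,\tau)\in(0,v_0/2)$ be the parameter of the point of the frozen separatrix at $g=0$ which reaches $\sigma=\pi$ in time $T_0-\tau$. For small $\theta$, the point $F^{2n_0}X^u(E,\theta,v(E,\tau))$ is again in the local chart. Call its coordinates $(E',\theta',v^s,N)$. They are functions of $(E,\theta,\tau)$, and the channel is $\{N=0\}$.

\begin{lemma}\label{lem:channel}
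The channel is a graph $\theta=\theta_*(E,\tau)=\OO(\eps)$. On it $|\pa_\tau\theta_*|\asymp\eps$ and $|\pa_\tau N|\asymp\eps^2$. The jump $\Delta(E,\tau)=E'-E$ along the channel has the following properties.
\begin{enumerate}
\item $\Delta$ and its derivatives are $\OO(\ex^{-c/\eps})$.
\item Every value of $\Delta(E,\cdot)$ is taken, up to a negligible error, at some $|\tau|\le2\eps$.
\item If $|\tau|\le\tau_0/2$, then $\Delta(E,\cdot)$ takes a value $-\Delta(E,\tau)(1+o(1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:fibers}, \eqref{eq:euler} and \eqref{eq:gluing}, the arrival point is $\OO(\eps)$-close in $(\sigma,Y,g)$ to a point of the stable whisker of $\TTT_E$, and differs from it by $A'(g)+\OO(\eps)$ in $J$. Here $g=g(E,\theta)$ is the frozen value. Therefore $E'-E=\eps\ol R_\Gamma A'(g)+\OO(\eps^2)$. Since $\II$ is almost conserved and $v^s$ is bounded away from zero, \eqref{eq:Ilocal} gives
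\[
N/\eps=\alpha(E,\theta,\tau)A'(g)+\OO(\eps),
\]
where $\alpha\ne0$ is smooth and independent of $\eps$. By \eqref{eq:interp}, the remainder is $\OO(\eps^{1/2})$ in every $C^k$. Since $A'(0)=0\ne A''(0)$, we obtain the graph $\theta_*=\OO(\eps)$, whose derivatives are $\OO(\eps^{1/2})$.

Applying $F$ once more preserves the channel and $\Delta$, up to negligible errors. It adds $\omega$ to $\theta$ and $\eps+\OO(\eps^2)$ to $\tau$. This proves Item 2. By Taylor's formula it also gives $\pa_\tau\theta_*=\eps\Omega+\OO(\eps^{3/2})$, and then $|\pa_\tau N|=|\pa_\theta N\,\pa_\tau\theta_*|\asymp\eps^2$. Item 1 follows from \eqref{eq:Ilocal} and \eqref{eq:interp}.

The reversor maps an orbit of the channel from $E$ to $E'$ to an orbit of the channel from $E'$ to $E$. So $\Delta(E',\tau')=-\Delta(E,\tau)$ for some $\tau'=-\tau+\OO(\eps)$. Since $\pa_E\Delta=o(1)$, Item 3 follows.
\end{proof}

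\begin{proposition}\label{prop:splitting}
Let $m(E)=\max_{|\tau|\le\tau_0}|\Delta(E,\tau)|$. There is $C_0$ such that $m(E)\ge\ex^{-C_0/\eps}$ for all $E\in\EE$ and all small $\eps$.
\end{proposition}

\section{The size of the jump: Proof of Proposition \ref{prop:splitting}}\label{sec:splitting}

Suppose that the proposition is false. Then there are sequences $\eps\to0$ and $E\to E_\infty\in\EE$ such that
\begin{equation}\label{eq:false}
\eps\log m(E)\to-\infty.
\end{equation}
We pass to subsequences freely. The frozen objects are those of the current value of $E$. They converge to those of $E_\infty$, and all estimates are uniform.

\subsection{Complex orbits and the passage near a singularity}

Each nonsingular point of $\SSS\cup\SSS'$ has a neighborhood in which its loop defines a return map $F$ on the section through the base point. This map satisfies \eqref{eq:euler}. Near the singular points we use Lemma \ref{lem:singular}. For real $\sigma$ we take the base point $\chi=0$.

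The sections of nearby points are related by the flow along the short path between their base points. These transition maps commute with $F$ and compose consistently. In the variables $(\sigma,Y,g,J)$ they are $\mathrm{Id}+\OO(\eps)$. Finitely many sections suffice. Thus we can iterate $F$ along a frozen trajectory with a bounded number of changes of section, and the result does not depend on when we make them. On the common vertical side of $\SSS$ and $\SSS'$, we approximate the base point by a polynomial in $\sigma$. This gives a single holomorphic section near that side, which we call the \emph{middle chart}.

Let $\xi^0(s,\vt)$ be the point of the frozen unstable manifold with $T^u=s$ and $g=\vt$, see \eqref{eq:strip}. For a large constant $\kappa$, let
\[
\QQ=\{|\Re s|<\tau_0,\ -\rho-\tau_0<\Im s<-\kappa\eps\}.
\]

\begin{lemma}\label{lem:passage}
Given $C_1$, there is $\kappa$ such that the following holds. Let $s\in\QQ$, $|\vt|<\tau_0$, and let $\xi$ be $C_1\eps$-close to $\xi^0(s-n_0\eps,\vt)$ in the variables $(\sigma,Y,g,J)$. Then $F^{n_0}(\xi)$ is defined and lies in the middle chart. Its coordinates are
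\[
(T^u,K,g,\JJ^u)=(s,0,\vt,0)+\Psi,
\]
where $\Psi$ is bounded, and $\Psi=\OO(\eps)$ if $\Im s<-\rho/2$. If $\eps\to0$ and $\Im s/\eps\to-\mathsf h>-\infty$, then every limit of $\Psi$ has the form $(0,K,0,0)$ with $|K|\asymp\ex^{-2\pi\mathsf h}$.
\end{lemma}

\begin{proof}
Fix a small $\de_0$. If $\Im s<-\de_0$, the frozen trajectory stays away from $\sigma_1$, and \eqref{eq:euler} gives $\Psi=\OO(\eps)$. Otherwise, let $s_j$ be the frozen time of the $j$-th iterate measured from the singularity, so that $s_{j+1}=s_j+\eps$. The orbit is $\OO(\eps)$-close to the frozen one until $\Re s_j=-\de_0$. We study the iterates with $|\Re s_j|\le\de_0$. The constants below do not depend on $\kappa$.

\emph{The equations.} Let $x_j$ be the coordinate of Lemma \ref{lem:singular}. Write $U(x)$ for the frozen potential at $g=\vt$, and $\sigma_1'$ for the derivative of $\sigma_1(0,g,\Gamma_E(g))$ at $\vt$. Put
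\begin{gather*}
W_j=-\im Y_j,\qquad \wt J_j=J_j+\sigma_1'Y_j,\qquad h_j=\tfrac12W_j^2+\tfrac12\big(U(x_{j-1})+U(x_j)\big),\\
\mathsf t_j=\mathsf t(x_j),\qquad l_j=\log(1/|s_j|),\qquad \Lambda_j=\max_{i\le j}l_i.
\end{gather*}
Assume inductively that, for $i\le j$,
\begin{equation}\label{eq:induction}
|\mathsf t_i-s_i|\le|s_i|/10,\qquad |h_i|\le1,\qquad |\wt J_i|\le C,\qquad |g_i-\vt|\le C\eps\Lambda_i.
\end{equation}
By \eqref{eq:time}, $x_j$ is in the sector of Lemma \ref{lem:singular}, with $|x_j|\asymp|s_j|l_j^{1/2}$ and $|W_j|\asymp l_j^{1/2}$. Also $(y_j,g_j,\Gamma_j)$ is $\OO(\eps\Lambda_j)$-close to $(0,\vt,\Gamma_E(\vt))$. Formula \eqref{eq:singular} then gives
\begin{align*}
W_{j+1}-W_j&=-\eps U'(x_j)+\OO\big(\eps^2\Lambda_j/|s_j|+\eps^3/|x_j|^3\big),\\
x_{j+1}-x_j&=\eps W_{j+1}+\OO\big(\eps^2\Lambda_j+\eps^4/|x_j|^3\big),\\
\wt J_{j+1}-\wt J_j&=\OO\big(\eps l_j+\eps^2\Lambda_j/|s_j|+\eps^3/|x_j|^3\big),\qquad g_{j+1}-g_j=\OO(\eps^2/|s_j|).
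\end{align*}
In the second line we used that the Poisson bracket $\{x,\wt R\}$ is only logarithmic. In the third one, the poles of the increments of $J$ and $\sigma_1'Y$ cancel to leading order. Summing the third line recovers the last two bounds in \eqref{eq:induction}. It also shows that $\wt J$ varies by $\OO(\de\log(1/\de))+o(1)$ while $|\Re s_j|\le\de$.

\emph{Energy and time.} The first two lines imply
\begin{equation}\label{eq:energy}
h_{j+1}-h_j=\tfrac12\big[U(x_{j+1})-U(x_{j-1})-U'(x_j)(x_{j+1}-x_{j-1})\big]+\OO\Big(\frac{\eps^2\Lambda_j^2}{|s_j|}+\frac{\eps^3}{|s_j|^3l_j}\Big).
\end{equation}
Let $d_\pm=x_{j\pm1}-x_j$. Then $|d_\pm/x_j|\asymp\eps/|s_j|$ and $d_++d_-=\OO(\eps^2/|x_j|+\eps^2\Lambda_j)$. The bracket equals $\frac12U''(x_j)(d_+^2-d_-^2)+\OO(\eps^3/|s_j|^3)$, so it is $\OO(\eps^3/|s_j|^3+\eps^2\Lambda_j^2/|s_j|)$. Since $h=\OO(\eps)$ initially,
\[
|h_{j+1}|\le C\eps\Lambda_j^3+C\eps^2/\min_{i\le j}|s_i|^2.
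\]
Now expand $(-2U)^{-1/2}$ on $[x_j,x_{j+1}]$ around the value $-U(x_j)-U(x_{j+1})=W_{j+1}^2-2h_{j+1}$ of $-2U$. The linear term integrates to zero, and we get
\[
\mathsf t_{j+1}-\mathsf t_j=\eps\big(1+\OO(|h_{j+1}|+\eps^2/|s_j|^2+\eps\Lambda_j)\big).
\]
For $\Re s_j\le0$ we have $\Lambda_j=l_j$, and powers of the logarithm are integrable. Therefore
\begin{equation}\label{eq:shift}
|\mathsf t_j-s_j|\le C\eps+\big(C\kappa^{-2}+o(1)\big)\max(\Re s_j,0).
\end{equation}
For large $\kappa$ this closes the induction. The orbit exits at distance $\OO(\kappa^{-2})+o(1)$ from the frozen trajectory in $(\sigma,Y,g)$, with $J$ bounded. By \eqref{eq:euler} it reaches the middle chart.

\emph{The limit.} Suppose $\Im s/\eps\to-\mathsf h$. Shift the indices so that $|\Re s_0|\le\eps$, and assume $\mathsf t_0/\eps\to\zeta$. By \eqref{eq:shift}, $\Im\zeta=-\mathsf h+\OO(1)$. For fixed $j$ we have $|W_j|\to\infty$ and $W_{j+1}-W_j\to0$. Hence $x_j/(\eps W_0)\to\zeta+j$ by \eqref{eq:time}. The errors in \eqref{eq:energy} add up to $o(1)$. By dominated convergence, the total change of $h$ tends to
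\[
\frac\cc2\sum_{j\in\ZZ}\Big(\log\frac{\zeta+j+1}{\zeta+j-1}-\frac2{\zeta+j}\Big)=\cc\,(\im\pi-\pi\cot\pi\zeta)=-\frac{2\pi\im\,\cc}{\ex^{2\pi\im\zeta}-1}.
\]
Past the singularity, the orbit thus converges to a frozen trajectory with $g=\vt$ and $|K|=|h|\asymp\ex^{-2\pi\mathsf h}$. By \eqref{eq:induction}, this trajectory leaves $\sigma_1$ at the same time as the separatrix. By the bound on the variation of $\wt J$, it does so with the same value of $\wt J$. As $\sigma\to\sigma_1$, we have $T^u\to-T_1$, and $\JJ^u-\wt J$ tends to a function of $g$ alone. So its coordinates $T^u$ and $\JJ^u$ are those of the separatrix.
\end{proof}

\subsection{Formulas for the whiskers}

Near $\Re s=-T_0$, the local whisker $X^u(E,\cdot,\cdot)$ is a graph over $(\sigma,g)$. Parameterize it by the $(\sigma,g)$ components of $\xi^0(s,\vt)$. Up to negligible errors, $F$ acts on the parameters as $(s+\eps,\vt)+\eps^2f(s,\vt)$, with $f$ holomorphic and bounded. Replace the parameters by $(s,\vt)-\eps\int f\,ds$. We obtain a parameterization $\Xi_0=\xi^0+\OO(\eps)$ with $F(\Xi_0(s,\vt))=\Xi_0(s+\eps,\vt)+\OO(\eps^3)$. In the unstable flow box coordinates, write
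\[
\Xi^u(s,\vt)=F^{n_0}\Xi_0(s-n_0\eps,\vt)=(s,0,\vt,0)+\Psi^u(s,\vt),\qquad s\in\QQ.
\]
By Lemma \ref{lem:passage}, $F^{n_0}$ is holomorphic and bounded on balls of radius $\eps$ around these initial points. So its Lipschitz constant there is $\OO(1/\eps)$. Together with \eqref{eq:euler} in the middle chart, this gives
\begin{equation}\label{eq:periodic}
\Psi^u(s+\eps,\vt)-\Psi^u(s,\vt)=\OO(\eps^2).
\end{equation}

\begin{lemma}\label{lem:fourier}
After decreasing $\tau_0$ and increasing $\kappa$,
\[
\Psi^u(s,\vt)=\psi^u(\ex^{-2\pi\im s/\eps},\vt)+\OO(\eps|s|),\qquad s\in\QQ,
\]
where $\psi^u(w,\vt)$ is holomorphic and bounded in a fixed bidisc, and $\psi^u(0,\vt)=\OO(\eps)$. Along a subsequence, $\psi^u\to(0,K^u(w,\vt),0,0)$, where $K^u(\cdot,\vt)$ has a simple zero at $w=0$.
\end{lemma}

\begin{proof}
Put $\zeta=s/\eps$. By the residue theorem,
\[
\Psi^u(\eps\zeta,\vt)=\oint\frac{\Psi^u(\eps\zeta',\vt)}{\ex^{2\pi\im(\zeta'-\zeta)}-1}\,d\zeta'.
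\]
The contour is the rectangle with sides $\Re\zeta'=\Re\zeta\pm\frac12$, top at $\Im\zeta'=-\kappa-1$, and bottom near the bottom of $\QQ/\eps$. The bottom contributes $\OO(\ex^{-c/\eps})$. On the vertical sides the kernel is bounded by $1$, and it decays exponentially below $\zeta$. By \eqref{eq:periodic}, these two sides together contribute $\OO(\eps^2|\zeta|)$. Moving the top side to $|\Re\zeta'|\le\frac12$ also costs $\OO(\eps^2|\zeta|)$. The integral over this segment is a bounded holomorphic function $\psi^u$ of $w=\ex^{-2\pi\im\zeta}$ and $\vt$. The other claims follow from Lemma \ref{lem:passage}, which gives $|K^u|\asymp|w|$.
\end{proof}

The same arguments, applied to $F^{-1}$ over $\SSS'$, give $\Xi^s$, $\psi^s$ and $K^s$ in the stable flow box coordinates.

\subsection{The whiskers cannot meet along a curve}

For $*=u,s$, the map $(S,w,\vt,j)\mapsto(S,0,\vt,j)+\psi^*(w,\vt)$ is biholomorphic for small $(w,\vt)$, with uniform bounds. We use it as a change of coordinates. In its own new coordinates, each whisker is
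\begin{equation}\label{eq:model}
\Xi^*(s,\vt)=(s,\ex^{-2\pi\im s/\eps},\vt,0)+\OO(\eps|s|).
\end{equation}
By \eqref{eq:gluing}, the passage from the new unstable coordinates to the new stable ones has the form
\[
(S,w,\vt,j)\mapsto\big(S+f_1(w,\vt),\ f_2(w,\vt),\ f_3(w,\vt),\ j+f_4(w,\vt)\big),\qquad f_i(0,0)=\OO(\eps).
\]
The limits of the functions $f_i$ satisfy
\[
f_1=-\AAA_K(K^u,\vt),\qquad K^s(f_2,\vt)=K^u,\qquad f_3=\vt,\qquad f_4=\AAA_g(K^u,\vt).
\]
Since $A''(0)\ne0$, the equation $f_4=0$ has a holomorphic solution $\vt=\vt_\eps(w)$ in a fixed disc. Let $\wt f_i(w)=f_i(w,\vt_\eps(w))$, so that $\wt f_i(0)=\OO(\eps)$. By Condition \ref{cond:3}, the limit of $\wt f_1$ is not constant. Define $\mathsf r=\mathsf r_\eps$ by
\[
\max_{|w|\le\mathsf r}|\wt f_1(w)-\wt f_1(0)|=\eps.
\]
Then $c\eps\le\mathsf r\to0$. Let $d\ge1$ be the order of vanishing of the limit of $\wt f_1$. Cauchy's inequality gives $\mathsf r^d=\OO(\eps)$, so the Taylor terms of degree greater than $d$ add up to $o(\eps)$ for $|w|\le\mathsf r$. Hence, along a subsequence and uniformly for $|W|\le1$,
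\[
\wt f_1(\mathsf rW)/\eps\to\mathcal P(W),\qquad \wt f_2(\mathsf rW)/\mathsf r\to b_0+b_1W,
\]
where $\mathcal P$ is a \emph{nonconstant} polynomial.

Let $\QQ'$ be the rectangle $|\Re s|<\tau_0/2$, $-\rho-\tau_0/2<\Im s<\frac\eps{2\pi}\log\mathsf r$. For $s\in\QQ'$ put $w=\ex^{-2\pi\im s/\eps}$, so that $|w|<\mathsf r$. We look for $(\vt,s',\vt')$, with $s'-s=\OO(\eps)$, such that $\Xi^u(s,\vt)$ and $\Xi^s(s',\vt')$ have the same first, third and fourth new stable coordinates. By \eqref{eq:model}, the equations are
\[
f_4(w,\vt)=\OO(\eps|s|),\qquad s'=s+f_1(w,\vt)+\OO(\eps|s|),\qquad \vt'=f_3(w,\vt)+\OO(\eps|s|).
\]
The distance from $\QQ'$ to the boundary of $\QQ$ is much larger than $\eps$. By Cauchy's estimates, the errors have Lipschitz constant $o(1)$ in the unknowns. So this triangular system has a unique solution, which is holomorphic in $s$, and the system is uniformly invertible. We have $s'=s+\wt f_1(w)+\OO(\eps|s|)$. The difference of the second coordinates is the holomorphic function
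\[
M(s)=\wt f_2(w)-w\exp\big(-2\pi\im\wt f_1(w)/\eps+\OO(|s|)\big)+\OO(\eps|s|).
\]
Thus $M/\mathsf r$ is bounded in $\QQ'$. At $s=\frac{\im\eps}{2\pi}\log(\mathsf rW)$, with $0<|W|<1$ fixed,
\begin{equation}\label{eq:limit}
M(s)/\mathsf r\longrightarrow b_0+b_1W-W\ex^{-2\pi\im\mathcal P(W)}.
\end{equation}

Now we use \eqref{eq:false}. The middle point of the real orbit of the channel with parameter $\tau$ is $\Xi^u(s,\vt)$, with $s=\tau-\im\rho+\OO(\eps)$ and $\vt=\OO(\eps)$. It lies on the stable whisker of $\TTT_{E+\Delta}$. So it is at distance $\OO(m(E)/\eps)$ from a point $\Xi^s(s',\vt')$ with $s'-s=\OO(\eps)$. By uniform invertibility, $M=\OO(m(E)/\eps)$ on a curve which crosses $\QQ'$ at height $-\rho+\OO(\eps)$.

In the part of $\QQ'$ above this curve, the harmonic measure of the curve at the point used in \eqref{eq:limit} is at least $c(W)\eps$. The two constants theorem gives
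\[
|M(s)|/\mathsf r\le C\big(m(E)/\eps^2\big)^{c(W)\eps}\longrightarrow0.
\]
Hence $W\ex^{-2\pi\im\mathcal P(W)}\equiv b_0+b_1W$. This is impossible for a nonconstant polynomial $\mathcal P$, and Proposition \ref{prop:splitting} is proven.

\section{The drifting orbits: Proof of Theorem \ref{thm:abstract}}\label{sec:shadowing}

Let $\de_\eps=\exp(-\eps^{-4/3})$. An \emph{arc with label $(E,\theta)$} is a graph over $v^u\in[-v_0,v_0]$ which is $\de_\eps$-close in $C^1$ to the segment $(E,\theta,0,v^u)$.

\begin{lemma}\label{lem:lambda}
Consider an arc with label $(E,\theta_*(E,\tau))$, $|\tau|\le\tau_0/2$, and let $(E',\theta')$ be the arrival coordinates of the corresponding orbit of the channel. If $\eps^{-3}\le n\le\ex^{C/\eps}$, then $F^{2n_0+n}$ maps a subarc onto an arc with label $(E',\theta'+n\omega(E'))+\OO(\de_\eps^{1/2})$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:channel}, the image of the arc under $F^{2n_0}$ contains a graph over $|v^u|\le\eps^4$ with slope $\OO(\eps^{-2})$. This graph meets $\{v^u=0\}$ at a point with $(E,\theta)=(E',\theta')+\OO(\de_\eps/\eps^2)$. Take $v_0$ small. By \eqref{eq:normal} and the intermediate value theorem, a subarc stays in $|v^u|\le v_0$ for $n$ iterates and then stretches from $v^u=-v_0$ to $v^u=v_0$. Along its orbits, up to negligible errors,
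\[
|v^s_j|\le\ex^{-c\eps j},\qquad |v^u_j|\le\ex^{-c\eps(n-j)}.
\]
So the products $v_j^sv_j^u$ are negligible, and \eqref{eq:normal} gives the stated values of $E$ and $\theta$.

Let $\mathsf s_j$ be the slope of the $j$-th image with respect to $v^u$. Differentiating \eqref{eq:normal}, we get $\mathsf s_{j+1}\le(1-c\eps)\mathsf s_j+C\eps|v^s_j|$ up to a negligible error, as long as $|v_j^u|\mathsf s_j$ is small. By induction, $\mathsf s_j\le C\eps^{-2}\ex^{-c'\eps j}$ up to a negligible error, and $|v^u_j|\mathsf s_j$ is indeed negligible. Thus $\mathsf s_n$ and $v_n^s$ are negligible, with bounds that do not depend on the initial arc.
\end{proof}

By Proposition \ref{prop:splitting} and Lemma \ref{lem:channel}, we have $\ex^{-C_0/\eps}\le m(E)\le\ex^{-c/\eps}$, and $m$ has Lipschitz constant $o(1)$. Moreover, $\Delta(E,\cdot)$ takes all values in $[-m(E)/2,m(E)/2]$ on $|\tau|\le2\eps$. By \eqref{eq:interp}, $|\pa_\tau\Delta|\le Cm(E)^{9/10}$.

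Let $\eta=\ex^{-C_2/\eps}$, with $C_2$ large. We call $E$ \emph{good} if $\omega(E)/2\pi$ is at distance at least $\eta$ from all rationals with denominator at most $m(E)^{-1/4}$. By Dirichlet's theorem, for good $E$ the points $n\omega(E)$, $0\le n\le1/\eta$, are $4\pi m(E)^{1/4}$-dense in the circle.

We claim that, for any $E$ and with $m=m(E)$, each of the two intervals $E\pm[m/4,m/2]$ contains an interval of good values of length $cm$. Indeed, the relevant rationals are $cm^{1/2}$ apart, so at most one of them matters. Since $\Omega$ is analytic and not constant, there is a fixed $d$ such that some derivative of $\omega/\eps^2$ of order between $1$ and $d$ is bounded away from zero on the interval. The bad values therefore lie in at most $d+1$ intervals of total length $\OO((\eta/\eps^2)^{1/d})$. This is $o(m)$ if $C_2>dC_0$.

Suppose that we have an arc as in Lemma \ref{lem:lambda} for which $E'$ is good, and choose a sign. Put $m'=m(E')$. Let $\tau'$, $|\tau'|\le2\eps$, be such that $E'+\Delta(E',\tau')$ is the midpoint of the good interval in $E'\pm[m'/4,m'/2]$. Choose $n\in[\eps^{-3},\eps^{-3}+1+1/\eta]$ with
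\[
\theta'+n\omega(E')=\theta_*(E',\tau')+\OO(m'^{1/4})\pmod{2\pi}.
\]
Lemma \ref{lem:lambda} gives an arc with label $(E'',\theta_*(E'',\tau''))$, where $E''-E'=\OO(\de_\eps^{1/2})$ and $\tau''-\tau'=\OO(m'^{1/4}/\eps)$. Its jump differs from $\Delta(E',\tau')$ by $\OO(m'^{23/20}/\eps)=o(m')$. So its arrival value is good again, and the step can be repeated.

We start from an exact segment whose arrival value is good. Each step changes $E$ by at least $\frac15\ex^{-C_0/\eps}$ in the chosen direction and takes at most $2/\eta$ iterates. We reverse the direction whenever $E$ comes $\eps$-close to an end of $\EE$. The nested compact subarcs have a common point, and its orbit is the required one. The lower bound for the crossing time follows from \eqref{eq:integral} and \eqref{eq:Ilocal}. This proves Theorem \ref{thm:abstract}.

\appendix

\section{Verification of the conditions at high order: Proof of Theorem \ref{thm:main}}\label{app:high}

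We enlarge $\BB$ slightly inside $\HH$. Put $n=p/q=a^{-3/2}$ and $\varphi=\sigma/p$, so that $t=\varphi+g+\ell/n$. A loop consists of $p$ revolutions of the asteroid. The estimates for one revolution are uniform for $(a,e)\in\BB$ and do not involve $p$. We drop the constant $-1/a$ from $R$.

\subsection{The singularity and the loops}

Let first $e_0=0$. Then $Z=Z_0(u)\ex^{-\im\varphi}$ and $Z^*=Z_0(-u)\ex^{\im\varphi}$, where
\begin{equation}\label{eq:Z0}
Z_0=z\ex^{-\im g-\im\ell/n}=\frac{a(1+\eta)^2}{1+\beta^2}\,\ex^{\im u-\im\ell/n},\qquad \eta=\beta\ex^{-\im u},\qquad \beta=\frac e{1+\sqrt{1-e^2}}.
\end{equation}
We have
\begin{equation}\label{eq:D}
\frac{d\log Z_0}{du}=\im D,\qquad D=\frac{1-\eta}{1+\eta}-\frac r{na}.
\end{equation}
The Jacobi integral of the Kepler problem reads
\[
(\dot z-\im z)(\dot z^*+\im z^*)=r^2+\frac2r-\frac1a-2G.
\]
In $\HH$, the right hand side has a unique zero $r_*\in(0,1)$. It is nonnegative along the real orbit, so $a(1+e)\le r_*$. Hence $r(\pm\im\nu_*)=r_*$ for some real $\nu_*$. The symmetry $u\mapsto-u$ exchanges the two factors, so we can choose the sign of $\nu_*$ such that $\dot z=\im z$ at $u=\im\nu_*$. This is a critical point of $Z_0$. There
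\begin{equation}\label{eq:saddle}
\ddot Z_0=(1-r_*^{-3})Z_0<0,\qquad \sqrt a\,e\sinh\nu_*=G-r_*^2,\qquad 0<\eta<1.
\end{equation}
The second formula follows from $r\dot r+\im G=z^*\dot z=\im r^2$, and the third from $D=0$.

\begin{lemma}\label{lem:lines}
Let $M(\nu)=\max_{\Im u=\nu}|Z_0|$. For $\nu$ between $0$ and $\nu_*$, the maximum is attained only at $\Re u\in2\pi\ZZ$, it decreases as $\nu$ moves towards $\nu_*$, and $M(\nu)M(-\nu)<1$.
\end{lemma}

\begin{proof}
Put $x=\beta\ex^\nu$ and $k=(e/n)\sinh\nu$. On the line $u=\vt+\im\nu$,
\[
\log|Z_0|=\text{const}+\log(1+x^2+2x\cos\vt)+k\cos\vt.
\]
This is a concave function of $\cos\vt$, with derivative $2x/(1+x)^2+k$ at $\cos\vt=1$. That derivative is positive for $\nu\ge0$. It is positive at $\nu_*$ by \eqref{eq:saddle}, and it increases with $\nu$ for $\nu\le0$. So $M(\nu)=Z_0(\im\nu)$ for all $\nu\ge\min(0,\nu_*)$. This function has a local minimum at $\nu_*$. It has no critical point strictly between $0$ and $\nu_*$, since $r<r_*$ there.

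If $\nu_*\le0$, then $M(\nu)M(-\nu)=r(\im\nu)^2<1$. If $\nu_*>0$, the displayed formula gives $M(-\nu)\le Z_0(-\im\nu)\ex^{2k}$, so the product is at most $(r_*\ex^{k_*})^2$. Since $na>1$, we have $a\le r_*-k_*$. By \eqref{eq:saddle},
\[
k_*=a(G-r_*^2)=a\Big(\frac1{r_*}-\frac{r_*^2}2\Big)-\frac12\le\frac{1-r_*^3}2-\frac{k_*}2.
\]
Thus $k_*\le1-r_*$ and $r_*\ex^{k_*}<1$.
\end{proof}

Let $h_*=-\log M(\nu_*)$. For $0\le h<h_*$, the lemma allows us to choose $\nu(h)$ continuously, equal to $0$ at $h=0$ and to $\nu_*$ near $h_*$, such that $|Z|,|Z^*|<1$ on $\Im u=\nu(h)$ when $\Im\varphi=h$.

If $\nu<0$, we must also avoid the zeros of $r$, which lie on $\Re u=\pi$ modulo $2\pi$. For this we add to the line a thin tent with its tip at $u=\pi$. This keeps the inequalities. Indeed, on the segment from $\pi+\im\nu$ to $\pi$ we have $D>0$, so $|Z_0|$ decreases. Also $M(-\nu')=r(\im\nu')^2/M(\nu')\le M(-\nu)$ for $\nu\le\nu'\le0$.

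Now let $e_0$ be small and $g$ arbitrary. The strict inequalities persist on compact sets. In a strip $|\Im\varphi-h_*|<2\de$, the function $Z$ has a nondegenerate critical point near $\im\nu_*$, where $\log Z=-B(\varphi)-v^2$. The function $\ex^{-B}$ is close to $\ex^{-h_*-\im\varphi}$. It equals $1$ at a single point $\varphi_1$ modulo $2\pi$. Put $h_1=\Im\varphi_1$. In this strip we deform the line near the critical point onto the real $v$-axis. The deformation can be made gradually, below the height $h_1$, within $\{|Z|,|Z^*|<1\}$. The contour then lies in $\UU$, except on the slit where $\ex^{-B}\in[1,\infty)$.

For $g=0$, the symmetry $(u,\varphi)\mapsto(-\bar u,-\bar\varphi)$ shows that $\varphi_1=\im h_1$ and that the slit is vertical. The $p$ revolutions of a loop correspond to the values $(\sigma+2\pi j)/p$ of $\varphi$. So we have loops for $0\le\Im\sigma<p(h_1+\de)$, outside the vertical slits over $\sigma_1+2\pi\ZZ$, where $\sigma_1=p\varphi_1$. They have properties (a) and (b) of Condition \ref{cond:2}. For (c) we use the next lemma, here and in Appendix \ref{app:low}.

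\begin{lemma}\label{lem:quadrilateral}
Assume that there are such loops up to a height $H_0>\Im\sigma_1$, that $\sigma_0=0$, and that $\Im U>0$ for $0<\Re\sigma<\pi$, $0<\Im\sigma<H_0$. Then the trajectory which issues from $\sigma_1$ moves to the right and upwards, and its slope is less than $1$ where $\Re U>0$. If it stays below a height smaller than $H_0$, then (c) holds.
\end{lemma}

\begin{proof}
The function $U$ is real on $(0,\sigma_1)$ and on $\Re\sigma=\pi$. By the Cauchy--Riemann equations it decreases upwards on the former and increases upwards on the latter. So it does not vanish there, and $\cc>0$. On the slit just above $\sigma_1$ we have $\Im U\approx\pi\cc$, so $\Im\mathsf t>0$ there by \eqref{eq:time}. Hence the curve $\mathsf t>0$ enters $\Re\sigma>0$. There $\sqrt{2U}$ lies in the open first quadrant, and its argument is less than $\pi/4$ if $\Re U>0$. Since $U$ has no zeros, a trajectory which stays below the top reaches $\Re\sigma=\pi$.
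\end{proof}

\subsection{The resonant potential}

Let $Q(\varphi)$ be the mean of $P$ with respect to $\ell$ over one revolution of the contour. It is $2\pi$-periodic and holomorphic in the slit strip, and
\[
R(\sigma)=\frac1p\sum_{j=0}^{p-1}Q\Big(\frac{\sigma+2\pi j}p\Big).
\]
As in Lemma \ref{lem:singular}, near $\varphi_1$ we have $Q=-\hat\cc(\varphi)\log(\im(\varphi-\varphi_1))$ plus a holomorphic function. For $e_0=0$ the coefficient $\hat\cc(\varphi_1)$ is positive. For $g=0$, the function $\hat\cc$ is real on the imaginary axis by symmetry. Let $R_k$ be the coefficient of $\ex^{-\im k\sigma}$ in $R$. Shifting the Fourier integral of $Q$ upwards around the slit gives
\begin{equation}\label{eq:Rk}
R_k=\ex^{\im kp\varphi_1}\Big(\int_0^\de\hat\cc(\varphi_1+\im s)\ex^{-kps}ds+\OO(\ex^{-kp\de})\Big),\qquad k\ge1.
\end{equation}
This holds uniformly for $(g,e)$ in a complex neighborhood of the real values.

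For large $p$ the first harmonic dominates all the higher ones. So $R$ has a unique maximum, it is nondegenerate, and it lies at $\sigma_0=0$ when $g=0$. The difference between $\ol R$ and the mean $R_0$ is exponentially small in $p$, with its derivatives. Moreover $A=8\sqrt{2|R_1|}\,(1+\OO(\ex^{-cp}))$, so
\begin{equation}\label{eq:logA}
\frac{d^2}{dg^2}\log A=-\frac p2\,\frac{d^2}{dg^2}h_1(g,\Gamma_E(g))+\OO(1).
\end{equation}

Take $g=0$. By \eqref{eq:Rk},
\begin{equation}\label{eq:poisson}
R=\text{const}+\int_0^\de\mathsf P(\ex^{-p(h_1+s)},\sigma)\,\hat\cc(\varphi_1+\im s)\,ds+R_{\rm rem},\qquad \mathsf P(x,\sigma)=\frac{1-x^2}{1-2x\cos\sigma+x^2}.
\end{equation}
Put $\xi=2\ex^{-ph_1}\cos\sigma$. The remainder is a real holomorphic function of $\xi$, of size $\OO(\ex^{-p\de})$ for $|\xi|\le200$. For $|\xi|\le100$, its imaginary part is therefore $\OO(\ex^{-p\de}|\Im\xi|)$. The imaginary part of the integral has the sign of $\Im\xi$, and its modulus is at least $c|\Im\xi|/p$. Hence $\Im U>0$ for $0<\Re\sigma<\pi$, $\Im\sigma>0$, $|\xi|\le100$.

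Let $w=\ex^{-\im(\sigma-\sigma_1)}$, so that $\Im w<0$ in this region. Up to exponentially small terms, $-pU$ is the integral of $\hat\cc(\varphi_1+\im s/p)\,w/(\ex^s-w)$ over $0<s<p\de$. Push the path slightly into $\Im s>0$, leaving $0$ at a positive angle. We obtain, uniformly in the region,
\begin{equation}\label{eq:log}
pU=\hat\cc(\varphi_1)\log(1-w)+\OO(1/p).
\end{equation}
In particular $\Re U>0$ in the band $3\le|w|\le3\ex^\pi$, which has height $\pi$. The trajectory of Lemma \ref{lem:quadrilateral} cannot cross this band. So Condition \ref{cond:2} holds for large $p$.

We also need $\AAA_{KK}(0,0)=-\int_{\sigma_1}^{\sigma_1+2\pi}(2U)^{-3/2}d\sigma$. We can integrate along a path which is fixed in the $w$-plane and use \eqref{eq:log}. With $v=\log(1-w)$ we have $d\sigma=-\im\,dv/(\ex^{-v}-1)$, and $v$ runs clockwise around the negative real axis. Hankel's formula for the Riemann zeta function gives
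\[
\int v^{-3/2}d\sigma=-4\sqrt\pi\,\zeta(-1/2)>0.
\]
Thus $\AAA_{KK}(0,0)$ has negative real part for large $p$. The mirror symmetry gives $\ol{\AAA(K,g)}=\AAA(\bar K,-\bar g)$, so at the origin $\AAA_{KK}$ is real and $\AAA_{Kg}$ is imaginary. The derivative of $\AAA_K$ along $\{\AAA_g=0\}$ at the origin is therefore
\[
\AAA_{KK}+|\AAA_{Kg}|^2/A''(0).
\]
Consequently, Condition \ref{cond:3} holds as soon as $A''(0)<0$.

\subsection{The secular potential}

The mean $R_0$ is the average of $P$ over both Keplerian orbits. Let $c_j=4^{-j}\binom{2j}j$. We use the expansions
\begin{equation}\label{eq:expansion}
\frac1{|z-z_0|}=\sum_{i,j\ge0}c_ic_j\frac{z^iz^{*j}}{z_0^{i+1/2}z_0^{*\,j+1/2}},\qquad z_0=\ex^{\im t}\Big(1+\frac{e_0}2(\ex^{\im t}-3\ex^{-\im t})\Big)+\OO(e_0^2).
\end{equation}
The second term of $P$ has zero mean in $t$. With $\langle\cdot\rangle$ the mean in $\ell$, we get
\begin{gather*}
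R_0=V_0(e)+e_0V_1(e)\cos g+\OO(e_0^2),\\
V_0=\sum_jc_j^2\langle r^{2j}\rangle,\qquad V_1=\sum_j2jc_jc_{j+1}\langle r^{2j}a(\cos u+e)\rangle.
\end{gather*}

\begin{lemma}\label{lem:secular}
We have $V_0'>0$, and $\gamma=V_1/V_0'$ satisfies $0<\gamma<1+e$. Moreover, $V_0$ is not an affine function of $G$.
\end{lemma}

\begin{proof}
Let $S_j$ be the mean of $\sin^2u\,(1+e\cos u)^j$ with respect to $u$. Integration by parts gives $V_0'=\sum_{j\ge1}d_j$ and $V_1=\sum_{j\ge1}o_j$, where
\[
d_j=2j(2j+1)c_j^2a^{2j}eS_{2j-1},\qquad o_j=2j(2j+3)c_jc_{j+1}a^{2j+1}eS_{2j+1}.
\]
Hence
\[
\frac{o_j^2}{d_jd_{j+1}}=\frac{2j(2j+3)}{(2j+1)(2j+2)}\,\frac{S_{2j+1}}{S_{2j-1}}<(1+e)^2,
\]
so $o_j<(1+e)(d_j+d_{j+1})/2$. This proves the bounds. For the last claim we use
\begin{equation}\label{eq:laplace}
\sum_jc_{m+j}c_jr^{2j}=\frac1\pi\int_0^1\frac{s^{m-1/2}\,ds}{\sqrt{(1-s)(1-sr^2)}}
\end{equation}
with $m=0$. For imaginary $e$ we have $\Re r=a<1$. So $V_0$ continues along the imaginary axis, where it is $\OO(\log|e|)$ at infinity. A nonconstant affine function of $G=\sqrt{a(1-e^2)}$ would grow linearly.
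\end{proof}

For $e_0=0$, the lemma says that the frequency of $R_0$ is nonzero and not constant. This persists for small $e_0$, uniformly in $a$, and then for $\ol R$ when $p$ is large. So Condition \ref{cond:1} holds.

It remains to prove $A''(0)<0$. At the critical point for $e_0=0$, write $z=\varrho\,\ex^{\im g}$ with $\varrho>0$, and $r=r_*$. Let $\varrho'$ be the derivative of $z\ex^{-\im g}$ with respect to $e$ at fixed $\ell$. The first variation of a critical value can be computed at the fixed critical point. Since $\ex^{\im t}=z$ at the singularity, \eqref{eq:expansion} gives
\[
h_1=h_*(e)-\frac{e_0}2\Big(\frac3\varrho-\varrho\Big)\cos g+\OO(e_0^2),\qquad h_*'=-\frac{\varrho'}\varrho.
\]
The level curves of $R_0$ are $e=\text{const}-\gamma e_0\cos g+\OO(e_0^2)$. Along them,
\begin{equation}\label{eq:h1}
h_1=\text{const}-\frac{e_0\cos g}{2\varrho}\,\big(3-\varrho^2-2\gamma\varrho'\big)+\OO(e_0^2).
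\end{equation}

\begin{lemma}
In all of $\HH$ we have $3-\varrho^2-2\gamma\varrho'>0$.
\end{lemma}

\begin{proof}
The eccentricity vector is $-\im G\dot z-z/r=-e\,\ex^{\im g}$. Since $\dot z=\im z$, we get $\varrho=er/(1-Gr)$. From $1/a=r^2+2/r-2G$ we get $e^2=(1-Gr)(1+Gr-2G^2/r)$. Differentiating \eqref{eq:kepler} and using $D=0$ and \eqref{eq:saddle},
\[
\varrho'=a+\Big(\frac{ae}{\sqrt{1-e^2}}+\frac\varrho n\Big)\sinh\nu_*=a\,\frac{2G-G^2r-r^2}{G(1-Gr)}.
\]
Put $N_1=(1-Gr)(3-\varrho^2)$ and $N_2=2(1-Gr)r\varrho'/a$. Expanding, one finds
\begin{align*}
N_1&=2r(1-G)^2+(1-r)(3+r)+Gr(1-r^2)>0,\\
N_1-N_2&=2r(G-r)^2/G+2r(1-G)^2+(1-r)^2(3-Gr)>0.
\end{align*}
The quantity in the statement, multiplied by $1-Gr>0$, is $N_1-(\gamma a/r)N_2$. It is positive because $0<\gamma a<a(1+e)\le r$.
\end{proof}

For small $e_0>0$, \eqref{eq:h1} shows that $h_1$ has a positive second derivative at $g=0$ along the level curves of $R_0$, uniformly in $\BB$. Fix such an $e_0$. By \eqref{eq:logA}, $A''(0)<0$ for all large $p$. All three conditions hold, and Theorem \ref{thm:main} follows from Theorem \ref{thm:abstract}.

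\subsection{Proof of Corollary \ref{cor:dense} and Theorem \ref{thm:planetary}}

For the corollary, choose finitely many resonances with $p$ large whose semimajor axes are sufficiently dense in $[a_-,a_+]$. Take the orbits of Theorem \ref{thm:main} for a slightly larger interval of eccentricities. In each crossing, $R_0$ runs in steps $\OO(\eps^2)$ through all the values that it takes on $\{e_-\le e\le e_+\}$. The difference $R-R_0$ is exponentially small in $p$, with its derivatives. By \eqref{eq:F}, during any one period of precession the pair $(g,e)$ therefore follows a level curve of $R_0$, as closely as we wish if $p$ is large and then $\mu$ is small. During any one iterate of $F$, the pair $(\ell,t)$ follows a curve $\sigma=\text{const}$, which is $\OO(1/p)$-dense in the torus. So in every crossing the orbit passes close to all states with $a=a_{p:q}$ and $e\in[e_-,e_+]$. This proves Corollary \ref{cor:dense}.

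For Theorem \ref{thm:planetary}, use heliocentric positions $z_0,z$ and barycentric momenta $\mu\mathsf p_0$, $\mathfrak m\mu\mathsf p$. The Hamiltonian, divided by $\mu$, is
\[
\frac{1+\mu}2|\mathsf p_0|^2-\frac1{|z_0|}+\mathfrak m\Big(\frac{1+\mathfrak m\mu}2|\mathsf p|^2-\frac1{|z|}-\frac\mu{|z-z_0|}+\mu\Re(\mathsf p\bar{\mathsf p}_0)\Big).
\]
Make the canonical dilations by $1+\mu$ and $1+\mathfrak m\mu$, and multiply by $1+\mu$. In Delaunay variables we get $-1/(2L_0^2)-\mathfrak m(1/(2L^2)+\mu P)$. The new $P$ is the sum of $|z-z_0|^{-1}$, a term which is holomorphic at the singularity and has constant secular mean at the resonance, and a remainder. The remainder is $\OO(\mu|B+v^2|^{-3/2})$ near the singularity, so it can be included in $P_2$.

Fix the energy so that $L_0=1$ at the resonance, and fix the angular momentum $G_0+\mathfrak mG=\sqrt{1-e_0^2}$. Measure $g$ from the perihelion of the outer planet, and let $t$ denote its mean anomaly. With $L_0=1+\mathfrak mI$, the canonical form divided by $\mathfrak m$ is $L\,d\ell+G\,dg+I\,dt$, up to a closed form. The reduction of Section \ref{sec:framework} leads again to an even Hamiltonian \eqref{eq:reduced}, with $q^2/a^2$ replaced by $q^2/a^2+\mathfrak mp^2$ in the constants. So Theorem \ref{thm:abstract} applies.

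In this appendix, the parameter $e_0$ is now replaced by a function of $e$ which is $e_0+\OO(\mathfrak m)$ with all derivatives, and the holomorphic part of $Q$ changes. The constructions leading to \eqref{eq:Rk}--\eqref{eq:log} are unaffected. The functions $R_0$ and $h_1$ do not depend on $p$, and they change by $\OO(\mathfrak m)$ up to constants. So the strict inequalities proven for them persist for small $\mathfrak m$. This proves Theorem \ref{thm:planetary}.

\section{Verification of the conditions in the Kirkwood gaps: Proof of Theorem \ref{thm:kirkwood}}\label{app:low}

Now $p,q$ are fixed, and we keep the notation \eqref{eq:Z0}, \eqref{eq:D}. Conditions \ref{cond:1} and \ref{cond:2} persist under small changes of $e_0$, which preserve the symmetry. Near $\sigma_1$ this follows from the Morse lemma and \eqref{eq:time}, and elsewhere from compactness. So we check them for $e_0=0$. The assumption $e<e_c$ says that the angular velocity of the asteroid exceeds $1$ even at the aphelion. That is, $\Re D>0$ for real $u$.

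\subsection{A curve of steepest descent}

Write $u=\vt+\im\nu$ with $0<\vt<\pi$, $\nu\ge0$ and $b:=e\cosh\nu\le1$. Then $\beta\le|\eta|\le1$. Let $\psi=\vt+2\arg(1+\eta)\in[0,\vt)$. The function
\[
\Im\log Z_0=\psi-(\vt+b\sin\vt)/n
\]
decreases in $\nu$. It is positive at $\nu=0$ and negative at $b=1$. Its zero set is thus a graph $\CCC$ over $\vt$. It joins the critical point $\im\nu_*$ to the point $\eta=-1$, where $Z_0=0$.

Put $\Pi(\eta)=\Re\frac{1-\eta}{1+\eta}$. A direct computation gives $\Pi(\eta)=\sin\psi/\sin\vt$. On $\CCC$ we therefore have
\begin{equation}\label{eq:ReD}
n\Re D=\frac{\sin\psi}\psi\Big(\frac\vt{\sin\vt}+b\Big)-1-b\cos\vt>0,
\end{equation}
because $\sin\psi/\psi>\sin\vt/\vt>\cos\vt$. In particular $Z_0$ is positive and decreasing along $\CCC$.

Extend $\CCC$ evenly and periodically in $\vt$, and let $\mathcal D$ be the region between $\CCC$ and the real axis. The harmonic function $\Re D$ is bounded below in $\mathcal D$, and it is nonnegative on the boundary, apart from the pole $\eta=-1$. Hence $\Re D>0$ in $\mathcal D$, and $|Z_0|$ decreases in $\nu$ there.

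We claim that $|r|^2\le G<1$ in $\mathcal D$. Indeed,
\[
\Re\frac Gr=\frac{na}2\big(\Pi(\eta)+\Pi(\beta^2/\bar\eta)\big).
\]
We know that $\Pi(\eta)\ge\Re r/(na)$. We also have $\Pi(0)=1\ge\Re r/(na)$: if $\Re\eta\ge0$ then $\Pi(\eta)\le1$, and otherwise $\Re r\le a$. The superlevel sets of $\Pi$ are discs, and $\beta^2/\bar\eta\in[0,\eta]$. So $\Re(G/r)\ge\Re r>0$, which proves the claim.

For $\Im\varphi=h\ge0$, define a contour as follows. Over each $\vt$, take the smallest $\nu\ge0$ with $\ex^h|Z_0|\le\sqrt G$, or the point of $\CCC$ if it is reached first. This depends continuously on $h$, is real for $h=0$, and avoids $r=0$. Since $ZZ^*=r^2$, we have $|Z^*|<1$ on the contour. We have $|Z|<1$, except possibly on $\CCC$. There $Z^p\in\ex^{-\im\sigma}\RR_+$ and $|Z|\le\ex^{h-h_*}$. So we obtain loops with properties (a) and (b), for all $\Im\sigma\ge0$ outside the vertical slits over $\im ph_*+2\pi\ZZ$.

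\subsection{Conditions \ref{cond:1} and \ref{cond:2}}

Since $p\ge3$, the second term of $P$ does not contribute to $R$ at orders $0$ and $1$ in $e_0$. By \eqref{eq:factor} and \eqref{eq:laplace}, after moving the contour to $\CCC$,
\[
R_k=\frac1{\pi^2a}\int_0^1\frac{ds}{\sqrt{s(1-s)}}\int_{\CCC\cap\{0<\vt<\pi\}}(sZ_0)^{kp}\,\Re\frac{du}{\sqrt{r^{-2}-s}},\qquad k\ge1.
\]
On $\CCC$ we have $du=\im|d\log Z_0|/D$. So the weight is positive if $D\sqrt{r^{-2}-s}$ has its argument in $(0,\pi)$.

Both $1/r$ and $(1-\eta)/(1+\eta)$ lie in the open first quadrant. Hence the argument of $\sqrt{r^{-2}-s}$ lies in $[\arg(1/r),\pi/2)$, and $\Im(D/r)>0$ by \eqref{eq:D}. The latter gives the lower bound, and \eqref{eq:ReD} gives the upper bound. Thus the $R_k$ are the moments of a finite positive measure $\varpi$ on $(0,\ex^{-ph_*}]$, and
\[
R(\sigma)=\text{const}+\int\mathsf P(x,\sigma)\,d\varpi(x),
\]
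with $\mathsf P$ as in \eqref{eq:poisson}. It follows that $\sigma=0$ is the unique maximum, that it is nondegenerate, and that $\Im U>0$ for $0<\Re\sigma<\pi$, $\Im\sigma>0$. As $\Im\sigma\to\infty$, the function $U$ tends to a positive limit, uniformly for $\Re\sigma$ in compact subsets of $(0,\pi]$. So the trajectory of Lemma \ref{lem:quadrilateral} is bounded, and Condition \ref{cond:2} holds.

For Condition \ref{cond:1}, we show that $\ol R=R(0)$ is not affine in $G$. It is the mean of $|z-z_0|^{-1}$ along the periodic orbit with a conjunction at the aphelion. If $a>1/2$, this mean is analytic for $0<e<1/a-1$ and tends to infinity at the right end. If $a<1/2$, it is analytic for $-\sqrt a<G<\sqrt a$, and it has the same limit $V_0(0)$ at the two ends, where the orbit is circular. It is not constant, since $\ol R>V_0(e)>V_0(0)$ for $0<e<e_c$. The value $a=1/2$ is not resonant. Thus Condition \ref{cond:1} holds on any interval without zeros of $\pa_e\ol R$.

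\subsection{Condition \ref{cond:3}}

By \eqref{eq:expansion} and the symmetry, along the level curves of $\ol R$ we have
\[
A=A_0(e)+e_0A_1(e)\cos g+\OO(e_0^2),
\]
where $e$ labels the curve at $e_0=0$. The product $A_1\pa_e\ol R$ is analytic on $(0,e_c)$. Let $\mathcal Z$ consist of its zeros and those of $\pa_e\ol R$. We prove that there are none near $e=0$.

Let $k=p-q\ge2$. As $e\to0$ with $\eta$ fixed,
\[
z\sim a\beta\ex^{\im g}(1+\eta)^2/\eta,\qquad r\sim a(1+\eta),\qquad \ex^{-\im\ell}\sim\eta\ex^\eta/\beta.
\]
Insert this in \eqref{eq:expansion}. To first order in $e_0$, the harmonics $R_j$ with $j\ge2$ are $\OO(e^{2k})+e_0\OO(e^{2k-1})$, and
\[
R_1=\alpha_0e^k(1+\OO(e^2))+e_0\alpha_1e^{k-1}\big(\ex^{-\im g}+\OO(e^2)\big).
\]
To write the coefficients, let $f_m=f_m(j)$ be the Taylor coefficients of $(1+\eta)^{2p+2j-1}\ex^{q\eta}$. Then
\begin{align*}
2^k\alpha_0&=\sum_{j\ge0}c_{p+j}c_j\,a^{p+2j}(f_k+2f_{k-1}+f_{k-2}),\\
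2^k\alpha_1&=\sum_{j\ge0}c_{p+j-1}c_j\,a^{p+2j-1}(3p+2j-2)f_{k-1}.
\end{align*}
The recurrence $(m+1)f_{m+1}=(2p+2j-1+q-m)f_m+qf_{m-1}$ gives $pf_{k-2}\le(k-1)f_{k-1}$ and
\[
k(f_k+2f_{k-1}+f_{k-2})=(3p+2j)f_{k-1}+pf_{k-2}\le(3p+2j-1+k)f_{k-1}.
\]
We also have $(3p+2j-2)c_{p+j-1}\ge(3p+2j-1)c_{p+j}$ and $a=(1-k/p)^{2/3}$. Comparing the two series term by term,
\[
\gamma_1:=\frac{\alpha_1}{k\alpha_0}\ge\frac1a\cdot\frac{3p-1}{3p-1+k}\ge\exp\Big(\frac{2k}{3p}-\frac k{3p-1}\Big)>1.
\]
For small $e$ we have $\pa_e\ol R\sim V_0'+2k\alpha_0e^{k-1}>0$. The level curves of $\ol R$ are $e=\text{const}-\bar\gamma e_0\cos g+\OO(e_0^2)$, where
\[
\bar\gamma=\frac{V_1+2\alpha_1e^{k-1}}{V_0'+2k\alpha_0e^{k-1}}+o(1)\qquad\text{as }e\to0.
\]
Since $V_0'\asymp e$ and $k\ge2$, the limit of $\bar\gamma$ is a convex combination of $\gamma(0)$ and $\gamma_1$ in which $\gamma(0)$ has positive weight. By Lemma \ref{lem:secular}, $\gamma(0)\le1<\gamma_1$. From $A\sim8\sqrt{2|R_1|}$ we get
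\[
\frac{A_1}{A_0}=\frac k{2e}\big(\gamma_1-\bar\gamma+o(1)\big)>0\qquad\text{for small }e.
\]
So $\mathcal Z$ has no accumulation point in $[0,e_c)$.

Take a compact interval of eccentricities in $(0,e_c)\setminus\mathcal Z$, and let $e_0>0$ be small. Then $A''(0)\ne0$. Write $\AAA=\AAA^0(K)+e_0\AAA^1(K,g;e_0)$. Since $\AAA^1_{gg}\approx-A_1\ne0$ at the origin, the set $\{\AAA_g=0\}$ is a graph over a disc in $K$ which does not depend on $e_0$. On it $\AAA_K=\AAA^0_K+\OO(e_0)$. It therefore suffices to show that, for $e_0=0$, the function
\[
\int_{\sigma_1}^{\sigma_1+2\pi}\big(2(K+U)\big)^{-1/2}d\sigma
\]
is not constant. Along the upper arcs of $\SSS$ and $\SSS'$, the values of $U$ stay at a positive distance from $(-\infty,0]$. So the integral continues analytically to all $K\ge0$ and tends to $0$ as $K\to\infty$. At $K=0$ it equals $2T_1>0$. This proves Condition \ref{cond:3}, and Theorem \ref{thm:kirkwood} follows from Theorem \ref{thm:abstract}.

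\end{document}
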